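\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{co}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Ch}{\hat{\mathbb C}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Puzzles and coding of Julia sets for rational maps with shrinking pullbacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree at least two. A puzzle for $f$ is a Markov partition of a neighborhood of the Julia set into finitely many discs, bounded by a finite graph on which $f$ is expanding. We prove that $f$ has a puzzle whose pieces shrink to points if and only if the pullbacks of small balls centered on the Julia set shrink uniformly. In particular, every topological Collet--Eckmann map has such a puzzle. The critical points may be recurrent, the Julia set may be disconnected or the whole sphere, and no iterate is taken. The graph can be chosen to miss the critical orbits in the Julia set, and the puzzle persists under all small perturbations of $f$.
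\end{abstract}

\maketitle

\section{Introduction}

A piecewise monotone map of an interval comes with a partition, cut out by its turning points. The partition codes the orbits. Since it survives perturbation, the itineraries of the turning points also organize the parameter space. A rational map $f:\Ch\to\Ch$ comes with nothing of this kind. Kameyama \cite{Ka} singled out this lack as the main obstacle to a kneading theory for rational maps. For subhyperbolic maps he studied instead all the codings given by geometric coding trees, and looked among them for almost one-to-one codings with simple tiles and small overlaps. Our purpose is to construct the missing partitions, for a class of maps far wider than the subhyperbolic one.

For polynomials, the role of the interval partition is played by the puzzles of Branner--Hubbard and Yoccoz (\cite{BH}, \cite{Hu}). Equipotentials and external rays cut a neighborhood of the Julia set $J$ into finitely many discs, and every component of the preimage of a disc lies in a disc. Puzzles have also been found for Newton maps (\cite{Ro}, \cite{DS}), for McMullen maps \cite{QWY}, and for some other families. These constructions depend on the particular way in which the Fatou components are arranged. They give nothing when $J=\Ch$.

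We will use no such structure. We call $f$ {\em shrinking} if, for some $r>0$, the diameters of the components of $f^{-n}(B(z,r))$ tend to zero uniformly in $z\in J$. The maps for which the convergence is exponential are exactly the topological Collet--Eckmann maps \cite{PRS}. They include the subhyperbolic, the semihyperbolic and the Collet--Eckmann maps. A puzzle is called {\em generating} if its pieces shrink to points under pullback. The precise definitions are in Section \ref{sec:def}.

\medskip
\noindent{\bf Puzzle Theorem} (Theorem \ref{thm:puzzle}).
A rational map has a generating puzzle if and only if it is shrinking. In that case the pieces can be taken arbitrarily small, and their boundaries can be taken disjoint from the orbits of all critical points in $J$.
\medskip

Thus every critical point in $J$ has a kneading sequence, and the nests of pieces give a coding of $J$ which is one-to-one almost everywhere (Corollary \ref{co:code}). As for interval maps, the partition serves in the parameter space too.

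\medskip
\noindent{\bf Persistence Theorem} (Theorem \ref{thm:pers}).
A puzzle for $f$ continues to a puzzle for every rational map of the same degree near $f$, and its graph moves holomorphically.
\medskip

Consequently, for every $\eps>0$ the maps having a puzzle of mesh less than $\eps$ form an open set which contains all the shrinking maps. On the other hand, there are rational maps with no puzzle at all (Section \ref{sec:none}).

The graph of the puzzle is obtained from the following result, which holds for any rational map. It may be regarded as a closing lemma in which points are replaced by continua and periodic orbits by invariant graphs.

\medskip
\noindent{\bf Closing Theorem} (a special case of Theorem \ref{thm:closing}).
Let $\Lambda$ be a nondegenerate locally connected continuum with $f(\Lambda)\subset\Lambda$, on which $f$ is expanding. Then every neighborhood of $\Lambda$ contains a finite graph $G$ with $f(G)\subset G$. Any finitely many nonconstant closed curves in $\Lambda$ can be approximated in such a graph.
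\medskip

Let us compare these statements with earlier general constructions. Farrell and Jones \cite{FJ} found invariant graphs for high iterates of expanding maps of surfaces. For high iterates of postcritically finite rational maps, invariant graphs are due to Cannon--Floyd--Parry \cite{CFP}, Bonk--Meyer \cite{BM}, Gao--Ha\"issinsky--Meyer--Zeng \cite{GHMZ}, and Cui--Gao--Zeng (\cite{CGZ1}, \cite{CGZ2}). Those graphs are drawn through the postcritical points, so that the tiles pull back without branching. This is impossible when a critical orbit is dense in the sphere. Our graphs avoid the critical orbits instead.

The closest work is that of Rees \cite{Re}. She constructs persistent Markov partitions for $f$ itself, assuming that every critical point is in the Fatou set and that the Fatou components are Jordan domains with disjoint closures. Her maps may have parabolic cycles, which shrinking maps do not have. For maps with recurrent critical points, the usual substitute for a puzzle is a nice set, that is, a suitable neighborhood of the critical set (Rivera-Letelier \cite{RL}, Przytycki--Rivera-Letelier \cite{PR}). As far as we know, puzzles had not been constructed for general Collet--Eckmann or semihyperbolic maps. We do not claim that our puzzles are canonical, nor that the boundary of each piece is a Jordan curve.

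Section \ref{sec:def} contains the definitions and Section \ref{sec:ex} some examples. In Section \ref{sec:further} we construct an invariant continuum which avoids the critical points in $J$ and has only small holes. In Section \ref{sec:arcs} we approximate it by an invariant finite union of arcs. These arcs may meet in Cantor sets, and Section \ref{sec:graph} replaces them by a finite graph, which proves Closing Theorem. Puzzle Theorem is proved in Section \ref{sec:puzzle}, and Persistence Theorem in Section \ref{sec:pers}.

\section{Definition}\label{sec:def}

Let $f$ be a rational map of degree at least two, with Julia set $J$.

\begin{nota}
Balls, distances and diameters are spherical unless another metric is specified. The distance to the empty set is infinite. Two maps are {\em $\eps$-close} if their uniform distance is less than $\eps$. A {\em pullback of level $n$} of a connected set $U$ is a component of $f^{-n}(U)$.

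A {\em graph} is a subset of $\Ch$ homeomorphic to a finite one-dimensional simplicial complex without isolated points. It need not be connected. A {\em disc} is a domain conformally equivalent to the unit disc.

If $U$ is a domain of small diameter, its {\em filling} $\hat U$ is the union of $U$ and all the components of $\Ch\sm U$ except the large one. The filling is a disc with $\partial\hat U\subset\partial U$, and it lies in every small ball containing $U$. The fillings of two disjoint small domains are nested or disjoint.
\end{nota}

We use freely the basic theory of rational maps \cite{Mi} and of continua \cite{Wh}. In particular, in a locally connected continuum the connected open sets are arcwise connected, and nearby points are joined by small arcs.

\begin{defi}\label{def:shr}
The map $f$ is {\em shrinking} if there exist $r>0$ and a decreasing sequence $\delta_n\to0$ such that, for every $z\in J$, each pullback of level $n$ of $B(z,r)$ has diameter at most $\delta_n$.
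\end{defi}

\begin{defi}\label{def:exp}
We say that $f$ is {\em expanding on} a compact set $L$ if there is a continuous conformal metric on $\Ch$ for which $\|Df\|>1$ at every point of $L$. The set $L$ need not be invariant.

Let us measure distances in such a metric. By compactness, there exist an open set $O\supset L$ and constants $\theta<1$, $r_0>0$ with the following property. For $x\in O$, the map $f$ is injective on $B(x,r_0)$ and has a $\theta$-Lipschitz inverse branch
$$g_x:B(f(x),r_0)\to B(x,r_0),\qquad g_x(f(x))=x.$$
If $x,f(x),\dots,f^{n-1}(x)\in O$, we put $g_{x,n}=g_x\circ g_{f(x)}\circ\dots\circ g_{f^{n-1}(x)}$. This map is $\theta^n$-Lipschitz, and by induction
\begin{equation}\label{eq:shadow}
\dist(f^j(x),f^j(y))<r_0\ \ (0\le j\le n)\quad\Longrightarrow\quad y=g_{x,n}(f^n(y)).
\end{equation}
In particular, no other orbit stays at distance less than $r_0$ from an orbit contained in $O$.
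\end{defi}

\begin{defi}
A {\em frame} is a compact set $X_0$ with $f^{-1}(X_0)\subset\inte X_0$. We write $X_n=f^{-n}(X_0)$. Each $X_n$ is a frame, and $x\in X_n$ if and only if $x,f(x),\dots,f^n(x)\in X_0$. The whole sphere is a frame.
\end{defi}

\begin{defi}
A {\em puzzle} for $f$ is a nonempty finite family $\mathcal P$ of disjoint discs such that
\begin{enumerate}
\item $X=\bigcup_{P\in\mathcal P}\overline P$ is a frame,
\item $G=\bigcup_{P\in\mathcal P}\partial P$ is a graph, and $f$ is expanding on $G$,
\item for $P\in\mathcal P$, each component of $f^{-1}(P)$ lies in a member of $\mathcal P$.
\end{enumerate}
The pullbacks of level $n$ of the members of $\mathcal P$ are the {\em pieces of depth $n$}. The puzzle is {\em generating} if their maximal diameter tends to zero as $n\to\infty$.
\end{defi}

\begin{rem}
By (1) and Montel's theorem, $J\subset\inte X$. By (3), $f(G)\cap X\subset G$, and each piece of depth $n+1$ lies in a piece of depth $n$. If $J=\Ch$, then $f(G)\subset G$ and $\mathcal P$ is the set of components of $\Ch\sm G$.
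\end{rem}

\section{Examples}\label{sec:ex}

\subsection{}
Let $f(z)=z^d$. The rays of arguments $2\pi j/d$ cut the annulus $1/2\le|z|\le2$ into $d$ sectors. These form a generating puzzle, and the nests of pieces give the $d$-adic coding of the unit circle.

\subsection{}
Przytycki, Rivera-Letelier and Smirnov \cite{PRS} proved that the topological Collet--Eckmann condition is equivalent to Definition \ref{def:shr} with exponentially small $\delta_n$. The condition holds if $f$ has no parabolic cycle and the derivative grows exponentially along the orbit of every critical value in $J$. Such maps with $J=\Ch$ form a set of positive Lebesgue measure in each degree \cite{As}. By Theorem \ref{thm:puzzle}, each of them has forward invariant graphs cutting the sphere into arbitrarily small discs.

\subsection{}\label{sec:none}
Let $f_\lambda(z)=z(z+\lambda)/(\lambda z+1)$. The fixed points $0$ and $\infty$ both have multiplier $\lambda$. Choose $\lambda$ on the unit circle satisfying Cremer's condition (\cite{Mi}, \S11), so that neither point is linearizable. Then $J=\Ch$ by the Fatou--Shishikura inequality \cite{Sh}. We claim that $f_\lambda$ has no puzzle.

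Suppose it has one, with graph $G$. By Theorem \ref{thm:pers}, for some $|\mu|<1$ the map $f_\lambda|G$ is conjugate to the restriction of $f_\mu$ to an invariant graph $G'$ on which $f_\mu$ is expanding. Hence $G'$ lies in the Julia set of $f_\mu$. Since $f_\mu$ is quadratic with two attracting fixed points, this Julia set is a Jordan curve on which $f_\mu$ is conjugate to angle doubling. As $G'$ is invariant and contains an arc, it is the whole curve. So every point of $G$ has two preimages in $G$. Therefore $G$ is completely invariant, and $J\subset G$, a contradiction.

\section{Further setting}\label{sec:further}

In this section $f$ is shrinking, with $r$ and $\delta_n$ as in Definition \ref{def:shr}.

\begin{lem}\label{lem:frame}
There is a frame $X_0$ with $\bigcap_nX_n=J$, such that $X_0\sm J$ contains no critical point and $X_0\cup f(X_0)$ lies in the open $r/2$-neighborhood of $J$. The map $f$ is expanding on every compact subset of $X_0$ which contains no critical point. In particular, all cycles in $J$ are repelling.
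\end{lem}

\begin{proof}
A parabolic basin or a rotation domain would contain a small ball which is mapped into some $B(z,r)$, $z\in J$, by infinitely many iterates. This is impossible. Hence the Fatou set is the union of finitely many attracting basins. Take an open neighborhood $U$ of the attracting cycles, with closure in the Fatou set and with $f(\overline U)\subset U$. Then $X_0=\Ch\sm f^{-k}(U)$ is as required for large $k$.

Let $L\subset X_0$ be compact and free of critical points. Take a compact neighborhood $L'$ of $L$, also free of critical points, with $f(L')$ in the $r/2$-neighborhood of $J$. If $\eta>0$ is small, all pullbacks of the balls $B(y,\eta)$, $y\in f(L')$, have diameter less than the distance from $L'$ to the critical set. For high levels this follows from shrinking, and for the finitely many other levels from the smallness of $\eta$.

Thus, if $x,\dots,f^{n-1}(x)\in L'$, the pullback of $B(f^n(x),\eta)$ containing $x$ is mapped conformally and has diameter at most $\delta_n$. By the Schwarz lemma, $\|Df^n(x)\|\ge2$ for all such orbit segments of a fixed large length. So $\|Df^n(x)\|\ge c\lambda^{2n}$ for all such segments, with constants $c>0$ and $\lambda>1$.

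Let $\chi:\Ch\to[0,1]$ be continuous, supported in $L'$, and equal to one on $L$. Put $b=\lambda\chi/\|Df\|$, with $b=0$ off $L'$. The series
$$u(x)=\sum_{n\ge0}\ \prod_{j<n}b(f^j(x))$$
converges uniformly, and $u=1+b\cdot(u\circ f)$. Therefore, on $L$, the map $f$ expands the spherical metric divided by $u$ at least by the factor $\lambda$.
\end{proof}

The induction in the next proof follows Rivera-Letelier's construction of nice sets (\cite{RL}, \cite{PR}). We measure the size of a set through its image under a high iterate. For this reason no rate of shrinking is needed.

\begin{pro}\label{pro:wall}
Let $A\subset J$ be finite and let $\eps>0$. There is a locally connected continuum $\Lambda$ such that $f(\Lambda)\subset\Lambda$, $\Lambda\cap A=\emptyset$, and every component of $\Ch\sm\Lambda$ is a disc of diameter at most $\eps$ which meets $J$. Every closed curve in $\Ch$ is $3\eps$-close to a closed curve in $\Lambda$.
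\end{pro}

\begin{proof}
We may assume that $\eps$ is small. Add to $A$ the cycles of its periodic points. Then discard each nonperiodic point whose orbit returns to $A$. An invariant set which misses the new $A$ also misses the old one. Now $a,f^k(a)\in A$ with $k\ge1$ only if $a$ is periodic.

Choose $k_0\ge1$ with $\delta_{k_0}<r/2$. Choose $m$ so that $3\delta_m$ is less than $\eps$ and less than the distance between any two points of $\bigcup_{0\le k<k_0}f^{-k}(A)$. For $a\in A$, let $U_a$ be the pullback of level $m$ of $B(f^m(a),r)$ containing $a$. The sets $U_a$ are disjoint. Take smoothly bounded discs $V_a\ni a$ with
$$f^m(V_a)\subset B(f^m(a),r/2),$$
so that $V_a\subset U_a$. Using linearizing coordinates, we arrange that for periodic $a$ the component of $f^{-1}(V_{f(a)})$ containing $a$ lies in $V_a$. Put
$$V=\bigcup_{a\in A}V_a,\qquad W_n=\bigcup_{j=0}^nf^{-j}(V),\qquad W=\bigcup_{n\ge0}W_n.$$

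We show by induction that the component of $W_n$ containing $a$ lies in $U_a$. This is clear for $n=0$. Let $W'$ be the union of those pullbacks of the discs $V_b$, of levels $1,\dots,n$, which are not contained in $V$. Then $W_n=V\cup W'$. Let $E$ be a component of $W'$ meeting $V_a$. Among the pullbacks forming $E$, let $V'$ be one of least level $k$, say a pullback of $V_b$. Then $f^k(E)$ is a connected subset of $W_{n-k}$ containing $b$, so $f^k(E)\subset U_b$. Hence
$$\diam E\le\delta_m,\qquad \diam f^m(E)\le\delta_k.$$
The set $V'$ contains a point of $f^{-k}(b)$, and this point is within $2\delta_m$ of $a$. If $k<k_0$, the point equals $a$. Then $a$ is periodic and $V'\subset V_a$, contrary to the definition of $W'$. So $k\ge k_0$, and $f^m(V_a\cup E)\subset B(f^m(a),r)$. Thus $E\subset U_a$. Since the sets $U_a$ are disjoint, the induction is complete.

It follows that the component of $W$ containing $a$ lies in $U_a$. Considering again a pullback of least level, we see that
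\begin{equation}\label{eq:W}
\text{every component of $f^{-n}(W)$ has diameter at most $\delta_{m+n}$.}
\end{equation}
As $W=W_{n-1}\cup f^{-n}(W)$, only finitely many components of $W$ are larger than any given size. So the filling of each component of $W$ lies in a maximal such filling. The maximal fillings are disjoint discs of diameter at most $\eps$, and they meet $J$. Their complement $\Lambda$ is therefore a continuum, and it misses $A$.

A connected subset of $\Ch\sm W$ lies either in $\Lambda$ or in one filling. The set $f(\Lambda)$ is connected and misses $W$. It has large diameter, because $\Lambda$ is $\eps$-dense in the sphere. Hence $f(\Lambda)\subset\Lambda$.

Suppose $\Lambda$ is not locally connected. Then there is a closed round annulus $R$ such that infinitely many components of $\Lambda\cap R$ cross $R$, that is, meet both boundary circles. They are also components of $R\sm W$. Any $l\ge2$ of them have disjoint polygonal neighborhoods in $R$ whose relative boundaries lie in $W$. These boundaries contain $l$ crossing arcs which alternate with the chosen components around $R$, and so lie in different components of $W\cap R$. Thus infinitely many components of $W\cap R$ cross $R$.

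Let $w$ be the width of $R$, and take $n$ with $\delta_n<w/6$. The set $W_{n-1}$ is a finite union of connected sets of diameter less than $w/6$. Add to each of them the components of $f^{-n}(W)$ that it meets. By (\ref{eq:W}), we obtain finitely many connected subsets of $W$, of diameter less than $w/2$, covering all components of $W$ of diameter at least $w$. A crossing component of $W\cap R$ meets the middle circle of $R$, and hence contains one of these sets. So there are only finitely many crossing components, a contradiction.

Finally, let $\gamma$ be a closed curve. If it misses $\Lambda$, a constant curve approximates it. Otherwise divide it, at finitely many points lying in $\Lambda$, into parts which are either very small or excursions into one complementary disc. Replace a very small part by a small path in $\Lambda$. The boundary of a complementary disc is a subcontinuum of $\Lambda$, so an excursion can be replaced by a path in $\Lambda$ within $\eps$ of that boundary.
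\end{proof}

\section{Invariant unions of arcs}\label{sec:arcs}

In this section and the next, $f$ is any rational map and $X_0$ is any frame. Invariance is required only inside the frames $X_n$. The reader interested in the case $J=\Ch$ may take $X_0=\Ch$ and ignore everything that concerns points leaving $X_0$.

We first redraw a graph inside a high preimage of itself and pass to the limit, as in \cite{FJ}, \cite{CFP} and \cite{BM}. Here the drawing must stay near $\Lambda$, where there may be no room to keep a vertex of high valence intact. We deal with this by an extremal choice of the graph.

\begin{pro}\label{pro:arcs}
Let $\Lambda$ be a nondegenerate locally connected continuum containing $\Omega=\Ch\sm\inte X_1$. Suppose that $f(\Lambda)\subset\Lambda$ and that $f$ is expanding on $\Lambda\cap X_0$. For every $\eps>0$, the $\eps$-neighborhood of $\Lambda$ contains a finite union of arcs $K$ such that $f(K\cap X_3)\subset K$ and every closed curve in $\Lambda$ is $\eps$-close to a closed curve in $K$.
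\end{pro}

\begin{proof}
We use the metric and the data $O,\theta,r_0$ of Definition \ref{def:exp} for $\Lambda\cap X_0$. Choose $\kappa>0$ so that $20\kappa$ is less than $\eps$, $r_0$, $\diam\Lambda$, and $\dist(X_{j+1},\Ch\sm X_j)$ for $j=0,1,2$. We also require that every point of $X_0$ within $6\kappa$ of $\Lambda$ belongs to $O$.

\smallskip
{\em Step 1. There is a connected graph $\Gamma_0\subset\Lambda$ such that every continuous map from a graph to $\Lambda$ is $\kappa$-close to a continuous map into $\Gamma_0$.}

Cover $\Lambda$ by finitely many connected relatively open sets $U_i$ of diameter less than $\kappa$. Mark a point in each nonempty intersection of a subfamily. We construct $\Gamma_0$ so that any two marked points of $U_i$ are joined in $\Gamma_0\cap U_i$.

Start with the marked points, and treat the pairs one at a time. For a given pair take an arc $\alpha\subset U_i$ joining it, and let $H$ be the complex built so far. Only finitely many components of $H\cap U_i$ meet $\alpha$, each in a compact set. Go to the last point of $\alpha$ in the component of the initial point, add the subarc from there to the next point of $H$, and continue in the same way. Finitely many additions join the pair.

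Given a map from a graph to $\Lambda$, subdivide so that each edge is mapped into some $U_i$. Send each vertex to the marked point of the intersection of all the $U_i$ containing its image. Send each edge to a path in the corresponding $\Gamma_0\cap U_i$.

\smallskip
{\em Step 2. An extremal graph.}

Let $\mathcal G$ be the class of connected graphs $\Gamma$ such that
\begin{itemize}
\item[(a)] $f^n(\Gamma)$ lies in the open $5\kappa$-neighborhood of $\Lambda$ for all $n\ge0$, and in $\Lambda$ for large $n$;
\item[(b)] some continuous map $\Gamma_0\to\Gamma$ is $\kappa$-close to the inclusion.
\end{itemize}
It contains $\Gamma_0$. Choose $\Gamma\in\mathcal G$ minimizing
$$c(\Gamma)=\sum_v\max\{0,\operatorname{valence}(v)-3\}.$$
Fix a finite set of {\em nodes} which contains all points of valence other than two and cuts $\Gamma$ into arcs of diameter less than $\kappa$.

Choose $\beta'\le\kappa$ so that a subset of $\Gamma$ of diameter at most $2\beta'$ contains no Jordan curve and at most one node. Call an arc of $\Gamma$ {\em short} if its diameter is at most $\beta'$. Two points $s,t$ are joined by at most one short arc, denoted by $[s,t]$. Choose $\beta\le\beta'/8$ so that this arc exists whenever $0<\dist(s,t)\le8\beta$, and so that the map in (b) is $(\kappa-3\beta)$-close to the inclusion. The integer $N$ will be large in terms of these choices. We write $F=f^N$.

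\smallskip
{\em Step 3. For large $N$ there is an embedding $\phi:\Gamma\to F^{-1}(\Gamma\cup\Omega)$ with these properties: $\phi$ is $3\beta$-close to the inclusion and is the identity outside $X_2$; the graph $\phi(\Gamma)$ satisfies {\rm(a)}; and $F$ maps each endpoint of $\phi(\Gamma)$ to a node or into $\Omega$.}

By (a), Step 1 and (b), the map $F|\Gamma$ is $3\kappa$-close to a map $\tau_0:\Gamma\to\Gamma$ sending the endpoints to nodes. Divide $\Gamma$ into segments whose $F$-images have diameter less than $\kappa$. Keep $\tau_0$ on the segments whose $F$-images come within $5\kappa$ of $X_1$. On every other segment use $F$, inserting a path of length less than $3\kappa$ at an end where this is needed for continuity. We obtain a map $\tau_1:\Gamma\to\Gamma\cup\Omega$. It is $4\kappa$-close to $F$, and it equals $F$ near $\Gamma\sm\inte X_N$.

Put $\phi_1(t)=g_{t,N}(\tau_1(t))$ for $t\in X_N$, and $\phi_1(t)=t$ otherwise. This map is continuous, $F\circ\phi_1=\tau_1$, and
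$$\dist(f^j(\phi_1(t)),f^j(t))\le4\kappa\theta^{N-j}\qquad(0\le j\le N).$$
For large $N$, the set $\phi_1(\Gamma)$ satisfies (a). Indeed, the estimate gives the required bound for those $j\le N$ with $f^j(\Gamma)\subset\Lambda$. For the finitely many other $j$, its right side tends to zero. For $j\ge N$ we use $F(\phi_1(\Gamma))\subset\Gamma\cup\Lambda$.

Fix, independently of $N$, a triangulation of $\Gamma$ with edges of diameter less than $\beta$. Decompose $\Gamma$ into disjoint closed stars $H_v$ of the vertices and the remaining closed middle segments $H_e$ of the edges. For large $N$, the locally connected continua $\phi_1(H_v)$, $\phi_1(H_e)$ have the same intersection pattern as the sets $H_v$, $H_e$.

For $e=vw$, choose an arc $T_e\subset\phi_1(H_e)$ from $\phi_1(H_v)$ to $\phi_1(H_w)$, meeting these sets only at its ends. In $\phi_1(H_v)$, choose a minimal tree $T_v$ containing the corresponding ends of the arcs $T_e$. If $v$ is an endpoint of $\Gamma$, we require that $T_v$ contain $\phi_1(v)$ too. The union $\Gamma'$ of all these sets is a graph, obtained from $\Gamma$ by replacing each vertex by a tree.

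Send $v$ to a point of $T_v$, and $vw$ to an arc in $T_v\cup T_{vw}\cup T_w$. This defines a map $\phi:\Gamma\to\Gamma'$ which is $3\beta$-close to the inclusion. Hence $\Gamma'\in\mathcal G$. If $v$ has valence $k\ge3$ and $T_v$ contains $b\ge1$ branch points of $\Gamma'$, then $T_v$ contributes $k-2-b$ to $c(\Gamma')$. The other vertices produce no branch points. By minimality, $b=1$ in every case.

So $\phi$ can be chosen to be a homeomorphism which agrees with $\phi_1$ at the endpoints. Away from the $3\beta$-neighborhood of $X_N$ the construction changes nothing, and we take $\phi$ to be the identity outside $X_2$.

\smallskip
{\em Step 4. The limit.}

We may assume $\theta^N\le1/4$. Put $\tau=F\circ\phi$. Consider the complete space of continuous maps $h:\Gamma\cup\Omega\to\Ch$ which are the identity outside $X_2$ and move no point by more than $4\beta$. For $t\in\Gamma$ define
$$(\Phi h)(t)=\begin{cases}g_{\phi(t),N}(h(\tau(t)))&\text{if }\phi(t)\in X_N,\\ \phi(t)&\text{otherwise,}\end{cases}$$
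and let $\Phi h$ be the identity on $\Omega$. The first formula gives $\phi(t)$ when $\tau(t)\notin X_2$, so $\Phi h$ is continuous. Thus $\Phi$ is a contraction of this space. Its fixed point $h$ satisfies $F\circ h=h\circ\tau$ on $\Gamma$. In particular,
\begin{equation}\label{eq:Finv}
F(h(\Gamma)\cap X_{N+2})\subset h(\Gamma).
\end{equation}
Up to time $N$, the orbit of $h(t)$ stays within $4\beta$ of that of $\phi(t)$, and hence within $6\kappa$ of $\Lambda$.

\smallskip
{\em Step 5. The set $h(\Gamma)$ is a finite union of arcs.}

Suppose $s\ne t$ are points of $\Gamma$ with $h(s)=h(t)$. Then $h(\tau(s))=h(\tau(t))$. So both $\dist(s,t)$ and $\dist(\tau(s),\tau(t))$ are at most $8\beta$. If $\tau(s)$ or $\tau(t)$ were within $\kappa$ of $\Omega$, both would be outside $X_2$. We would get $\phi(s)=h(s)=h(t)=\phi(t)$, which is impossible. Hence both points are in $\Gamma$, at distance more than $\kappa$ from $\Omega$.

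Put $g=g_{\phi(s),N}$. By (\ref{eq:shadow}) we have $g(\tau(t))=\phi(t)$. Therefore $\tau(s)\ne\tau(t)$, and $\alpha=g([\tau(s),\tau(t)])$ is an arc from $\phi(s)$ to $\phi(t)$.

At most one point of $\alpha$ is mapped by $F$ to a node. Let $\alpha'$ be the rest of $\alpha$. Near a point of $\alpha'$, the set $F^{-1}(\Gamma\cup\Omega)$ is an open arc which contains no endpoint of $\phi(\Gamma)$. Hence $\phi(\Gamma)\cap\alpha'$ is open and closed in $\alpha'$. Each component of $\alpha'$ contains $\phi(s)$ or $\phi(t)$, so $\alpha\subset\phi(\Gamma)$. The arc $\phi^{-1}(\alpha)$ has diameter at most $\beta'/4+6\beta\le\beta'$, and so it is $[s,t]$.

By (\ref{eq:shadow}) again, $h([s,t])=g(h([\tau(s),\tau(t)]))$. Thus
$$\diam h([s,t])\le\tfrac14\diam h([\tau(s),\tau(t)]).$$
Taking the supremum over all such pairs, we find that $h$ is constant on $[s,t]$. So the restriction of $h$ to a short arc has connected fibers, and its image is an arc or a point. Since $h(\Gamma)$ is connected and nondegenerate, the assertion follows.

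\smallskip
{\em Step 6. Conclusion.}

Put $A_0=h(\Gamma)$. For $1\le j<N$, choose a finite union of arcs $A_j$ with $A_0\cap X_{j+2}\subset A_j\subset A_0\cap X_j$. The map $f^j$ is locally injective on $A_j$. Therefore
$$K=\bigcup_{j=0}^{N-1}f^j(A_j)$$
is a finite union of arcs, lying within $6\kappa$ of $\Lambda$. If $x\in A_j$ and $f^j(x)\in X_3$, then $x\in X_{j+3}$. Hence $f^{j+1}(x)\in K$, by the choice of $A_{j+1}$ or by (\ref{eq:Finv}). By Step 1, (b) and Step 4, every closed curve in $\Lambda$ is $3\kappa$-close to one in $A_0$.
\end{proof}

\section{Invariant graphs}\label{sec:graph}

The union of the images of an $f^N$-invariant graph need not be a graph. This difficulty is discussed in \cite{Re} and \cite{CGZ1}. Like Rees, we look for a graph near the union, but by a different method.

We cut $K$ at finitely many points, and enlarge the resulting set of itineraries to a subshift of finite type. This is the familiar way to enlarge a zero-dimensional hyperbolic set (cf.\ \cite{An}). The enlarged set turns out to be finitely ramified. In it we choose trees by a recursion of the kind Hata \cite{Ha} used for arcs in self-similar sets.

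\begin{pro}\label{pro:graph}
Let $K$ be a finite union of arcs such that $f(K\cap X_0)\subset K$ and $f$ is expanding on $K\cap X_0$. Let $\gamma_1,\dots,\gamma_p$ be nonconstant closed curves in $K$, and let $\eps>0$. The $\eps$-neighborhood of $K$ contains a graph $G$ such that $f(G\cap X_1)\subset G$ and each $\gamma_j$ is $\eps$-close to a closed curve in $G$.
\end{pro}

We use the metric and the constants $\theta,r_0$ of Definition \ref{def:exp} for $K\cap X_0$. Fix $\eta>0$ such that
\begin{itemize}
\item $10\eta$ is less than $\eps$, $r_0$, $\dist(X_1,\Ch\sm X_0)$ and each $\diam\gamma_j$,
\item $\theta(\eta+r_0/2)\le r_0/2$,
\item $\diam f(E)<r_0/4$ whenever $\diam E\le\eta$.
\end{itemize}

\begin{defi}
A point of $K$ is {\em regular} if it has a neighborhood in $K$ which is an open arc. A regular point has two {\em sides}, the germs of the two halves of this arc. A point is {\em cyclic} if it is periodic and its orbit lies in $X_0$.
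\end{defi}

Local injectivity of $f$ gives the following fact.
\begin{itemize}
\item[(R)] Let $x\in\inte X_0$ be an interior point of an arc in $K$, and suppose $f(x)$ is regular. Then $x$ is regular, and $f$ maps a neighborhood of $x$ in $K$ homeomorphically onto a neighborhood of $f(x)$ in $K$.
\end{itemize}

\begin{lem}\label{lem:cut}
There is a finite set $S$ of regular points with $f(S\cap\inte X_0)\subset S$ such that
\begin{enumerate}
\item every component of $K\sm S$ has diameter less than $\eta$,
\item the two sides of a cyclic point of $S$ lie in different components of $K\sm S$, and the closure of each of these contains just two points of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an open subarc of one of the arcs forming $K$. Shrinking it finitely many times, we make it lie, for each of these arcs, either in its interior or in its complement. Then it consists of regular points. So the compact set of nonregular points is nowhere dense in each of the arcs. Being a finite union of compact zero-dimensional sets, it is totally disconnected.

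We deduce:
\begin{itemize}
\item[($*$)] For $\delta>0$, any set of regular points which is dense in $K$ has a finite subset $R$ such that the components of $K\sm R$ have diameter less than $\delta$.
\end{itemize}
Otherwise, take increasing finite subsets $R_n$ with dense union, and components of $K\sm R_n$ of diameter at least $\delta$. A Hausdorff limit of their closures is a nondegenerate continuum, so it contains a regular point $x$. But for large $n$, a fixed small arc neighborhood of $x$ has both ends in $R_n$, and it contains every component that meets it. This is a contradiction.

The {\em trajectory} of $x\in K$ is its orbit, up to and including the first point outside $\inte X_0$ if there is one. Call $x$ {\em good} if its trajectory is a finite set of regular points. We show that every arc $I\subset K$ contains a good point.

Suppose first that $f^n(I)\not\subset X_0$, with $n$ minimal. Pass to a subarc on which $f^n$ is injective and takes values outside $X_0$. A dense set of its points $x$ have $x,\dots,f^n(x)$ all regular, and these points are good.

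Suppose next that all images of $I$ lie in $X_0$. Take $R$ from ($*$) with $\delta=\eta$. For $a\in R$ choose a closed arc $I_a$ of regular points, of diameter less than $\eta$, with $a$ in its interior. An arc in $K$ of diameter more than $10\eta$ has a subarc of diameter at least $\eta$ at distance at least $\eta$ from both of its ends. Hence it contains some $I_a$. By (\ref{eq:shadow}), the images of a small subarc of $I$ eventually have diameter more than $10\eta$. At the first such time the iterate is still injective on it.

Thus an iterate of $f$ maps a subarc of the interior of $I$ homeomorphically onto some $I_a$. The same applies to $I_a$ in place of $I$. Continuing until an index repeats, we find a periodic point in the interior of some $I_a$, and a point of $I$ mapped to it. All points of this orbit are interior points of arcs in $K$. By (R), they are regular.

So the good points are dense. Apply ($*$) to them and add the trajectories. We get a finite set $S_0$ with all the required properties except (2).

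On each side of each cyclic $s\in S_0$, take an arc $I$ close to $s$ and not containing $s$. If some image of $I$ leaves $X_0$, then $I$ contains a good point whose orbit leaves $X_0$. Otherwise a subarc of $I$ is mapped homeomorphically onto an arc of diameter more than $10\eta$, whose interior meets $S_0$. By (R), $I$ then contains a good point mapped into $S_0$. Add the trajectories of these good points to $S_0$. No new cyclic point appears, and (2) now holds.
\end{proof}

Call the closure of a component of $K\sm S$ {\em live} if it meets $X_1$. The live sets $K_1,\dots,K_q$ lie in $\inte X_0$. Let $K_*$ be the union of the other closures.

Let $m$ be a large integer. By ($*$), we can add finitely many regular points of $K_*$ to $S$ so as to cut $K_*$ into parts of diameter at most $\theta^m\eta$. Let $S'$ be the enlarged set. The closures $K_{q+1},K_{q+2},\dots$ of these parts are called {\em dead}. Each $K_i$ is a connected finite union of arcs. We regard the indices as live or dead letters. Note that $S$, $K_*$ and the live sets do not depend on $m$.

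\begin{defi}
A sequence $w=w_0w_1\cdots$ is {\em complete} if it is an infinite sequence of live letters, or consists of finitely many live letters followed by one dead letter. A point $z\in K$ is {\em generic} if its orbit misses $S'$. All but countably many points of $K$ are generic. The {\em itinerary} of a generic $z$ is the complete sequence $w$ with $f^j(z)\in K_{w_j}$.

A sequence is {\em admissible} if each of its subwords of length at most $m+1$ begins some itinerary. An admissible word is {\em full} if it has length $m+1$, or is shorter and complete. Every complete admissible $w$ begins with a unique full word. A generic point whose itinerary begins with the same full word is a {\em witness} for $w$.
\end{defi}

For a live letter $i$, choose $x_i\in K_i$ and put $g_i=g_{x_i}$. This branch inverts $f|K_i$. Let $D_i$ be the closed $r_0/2$-neighborhood of $K_i$. If $ij$ is admissible, the choice of $\eta$ shows that $g_i$ is defined on $D_j$ and that $g_i(D_j)\subset D_i$. For a complete admissible $w$, put
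$$\pi(w)=\begin{cases}\bigcap_{n}g_{w_0}\circ\dots\circ g_{w_{n-1}}(D_{w_n})&\text{if $w$ is infinite,}\\ g_{w_0}\circ\dots\circ g_{w_{n-1}}(K_{w_n})&\text{if $w=w_0\cdots w_n$.}\end{cases}$$
If $x\in\pi(w)$, we call $w$ an {\em address} of $x$. If $w_0$ is live, then $w_1w_2\cdots$ is an address of $f(x)$. Every witness $z$ for $w$ satisfies
\begin{equation}\label{eq:witness}
\dist(x,z)\le2r_0\theta^m.
\end{equation}

Let $s\in S$. Follow a side of $s$ under $f$ until it lies in a dead set, and record the sets $K_i$ in which it lies. By (R) this is well defined. The two sides give two addresses $w^+(s)$ and $w^-(s)$ of $s$.

\begin{lem}\label{lem:addr}
For large $m$ the following hold.
\begin{enumerate}
\item The only addresses of $s\in S$ are $w^\pm(s)$, and they differ within the first $m$ letters.
\item If a point has two addresses with different first letters, then it lies in $S'$. If one of these letters is live, the point lies in $S$.
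\item No point has three addresses.
\end{enumerate}
\end{lem}

\begin{proof}
Call $s\in S$ {\em transient} if its orbit leaves $\inte X_0$. Fix $k\ge1$ so that the transient points leave within $k$ steps, and so that $f^k(s)$ is cyclic for all other $s\in S$. Choose arc neighborhoods $I_s$ with the following property. For the first $k$ steps of the trajectory of $s$, the iterate $f^j$ maps $I_s$ homeomorphically onto a neighborhood of $f^j(s)$ in $K$ which contains no other point of $S$. These choices do not depend on $m$.

For large $m$, the sequences $w^\pm(s)$ differ within the first $k+1$ letters. If $s$ is not transient, this is Lemma \ref{lem:cut} (2). If $s$ is transient, it holds because a sufficiently small dead set cannot contain both sides of a point of $S$.

The sets $K_1,\dots,K_q,K_*$ meet each other only in $S$. By (\ref{eq:witness}), there exist $\rho_m\to0$ with the following property. A point having two addresses with different first letters, not both dead, is within $\rho_m$ of $S$. So let $x$ be within $\rho_m$ of $s\in S$, let $w$ be an address of $x$, and let $z$ be a witness. For large $m$ we have $z\in I_s\sm\{s\}$.

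Suppose $s$ is transient. Then $w=w_0\cdots w_n$ is the itinerary of $z$, with $n\le k$. For large $m$, the small set $K_{w_n}$ is an arc in $f^n(I_s)$ on one side of $f^n(s)$. Hence $\pi(w)$ is the corresponding arc in $I_s$, and it lies in $K_{w_0}$. If $x=s$, it follows that $w=w^\pm(s)$. If $x$ has another address $w'$ with $w'_0\ne w_0$, not both dead, then $x\in K_{w_0}\cap K_{w'_0}\subset S$.

Suppose $s$ is not transient. The first $k+1$ letters of $w$ are those of $w^+(s)$ or $w^-(s)$, according to the side containing $z$. Let $x$ have another address $w'$ with $w'_0\ne w_0$. The two witnesses lie on different sides, so $w_k$ and $w'_k$ are different live letters. Hence $f^k(x)$ is within $\rho_m$ of a point of $S$. By continuity that point is $f^k(s)$. Repeating the argument, we see that the whole orbit of $x$ stays at distance less than $r_0$ from the orbit of $s$. Thus $x=s$.

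Now let $w$ be any address of this $s$. For each $n$, the word $w_n\cdots w_{n+k}$ belongs to one side of $f^n(s)$. Two consecutive such words share the letter $w_{n+k}$, which determines the side. So $w=w^\pm(s)$. This proves (1) and (2), since two dead sets meet only in $S'$.

If a point had three addresses, we could remove their common beginning. This would give a point with three addresses, not all with the same first letter. By (1) and (2), that point is in $S'\sm S$ and the three addresses are dead letters. But a regular point lies in at most two of the sets $K_i$.
\end{proof}

Fix $m$ as in Lemma \ref{lem:addr}, with $2r_0\theta^m<\eta$. For a word $u$, let $Y_u$ be the set of points having an address which begins with $u$. This set is compact, since a sequence of complete admissible sequences has a subsequence which is constant or converges to an infinite admissible sequence. By (\ref{eq:witness}), $Y_u$ lies within $\eta$ of $K_{u_0}$, so $\diam Y_u\le3\eta$. Since generic points are dense, the sets $Y_u$ with $u$ full cover $K$.

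Let $T$ be the set of points lying in $Y_u$ for two different full words $u$. By Lemma \ref{lem:addr}, $S\subset T\subset\bigcup_{j\le m}f^{-j}(S')$, so $T$ is finite. Let $u=iu'$ be a full word with $i$ live. The definition of admissibility gives
\begin{equation}\label{eq:markov}
Y_u=\bigcup_vg_i(Y_v),
\end{equation}
where $v$ runs over the full words beginning with $u'$. Two sets on the right meet only in $f^{-1}(T)$. Moreover,
\begin{equation}\label{eq:leaf}
\text{each $t\in T\cap Y_u$ lies in exactly one of the sets $g_i(Y_v)$, and $f(t)\in T$.}
\end{equation}
Indeed, $t$ has exactly two addresses, and only one of them begins with $u$. If they have the same first letter, their shifts still begin with different full words. If not, then $t\in S\cap K_i$, and so $f(t)\in S$.

\begin{proof}[Proof of Proposition \ref{pro:graph}]
A {\em block} is a component of some $Y_u$, with $u$ full, which contains at least two points of $T$. These points are its {\em terminals}. There are finitely many blocks, and they meet each other only in $T$. A block is called live or dead according to the first letter of $u$.

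A dead block is one of the dead sets. By Lemma \ref{lem:addr}, each of its terminals is a regular point with only one side in the block.

Let $E\subset Y_u$ be a live block. Its {\em children} are those sets $g_i(E')$ contained in $E$ for which $E'$ is a block in one of the sets $Y_v$ of (\ref{eq:markov}). The terminals of a child are the images of the terminals of $E'$. Form the abstract bipartite graph in which each child is adjacent to its terminals.

We claim that all terminals of $E$ lie in one component of this graph. On the finite set $Q=Y_u\cap f^{-1}(T)$, consider the equivalence relation generated by lying in the same component of some $g_i(Y_v)$. Let $Q_0$ be a class. Each $g_i(Y_v)$ has an open and closed subset which meets $Q$ exactly in $Q_0\cap g_i(Y_v)$. The union of these subsets is open and closed in $Y_u$. Hence the terminals of the connected set $E$, which lie in $Q$ by (\ref{eq:leaf}), are all equivalent. This proves the claim. Choose a subtree $\mathcal T(E)$ of the bipartite graph containing the terminals of $E$. By (\ref{eq:leaf}), they are leaves of $\mathcal T(E)$.

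For every block $E$ and every ordered pair $a\ne b$ of its terminals, we now define a path $\gamma(E,a,b)$ from $a$ to $b$. In each dead block fix a tree containing the terminals, and use the arcs of that tree. For a live block $E$, let
$$a=t_0,\ E_1,\ t_1,\ \dots,\ E_l,\ t_l=b$$
be the simple path in $\mathcal T(E)$. We require that $\gamma(E,a,b)$ be the concatenation, on $l$ equal time intervals, of the paths
\begin{equation}\label{eq:rec}
g_i\circ\gamma(f(E_j),f(t_{j-1}),f(t_j)),\qquad j=1,\dots,l.
\end{equation}
This is the fixed point equation of a contraction, acting on families of paths in the sets $D_i$ with the given ends. So it has a solution. The greatest distance $\Delta$ from a point of one of the paths to its block satisfies $\Delta\le\theta\Delta$. Hence $\gamma(E,a,b)$ lies in $E$.

\smallskip
{\em The path $\gamma(E,a,b)$ contains no terminal $t$ of $E$ other than $a$ and $b$.}
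For dead $E$ this is clear, because $t$ has only one side in $E$. Suppose that $E$ is live and that the path contains such a $t$. Then $t$ lies on one of the paths (\ref{eq:rec}). It differs from $t_{j-1}$ and $t_j$, since it is a leaf of $\mathcal T(E)$. So $f(t)$ is a third terminal on a path of the block $f(E_j)$. We repeat this argument, and we never arrive at a dead block.

Hence $t$ has an infinite address. By Lemma \ref{lem:addr}, the orbit of $t$ enters $S$, and then it reaches a cyclic point $s$. We obtain a block with three terminals in some $Y_u$, where $u=u_0\cdots u_m$ begins $w^+(s)$ or $w^-(s)$. By Lemma \ref{lem:addr}, $f^m$ maps $T\cap Y_u$ into $S\cap K_{u_m}$. This set has two points by Lemma \ref{lem:cut} (2). As $f^m$ is injective on $Y_u$, we have a contradiction.

\smallskip
{\em The union $B_E$ of the paths $\gamma(E,a,b)$ contains no Jordan curve.}
This is clear for dead $E$. For live $E$, group the paths (\ref{eq:rec}) according to the child $E'$ in which they lie. This writes $B_E$ as a union of compact sets $B(E')\subset g_i(B_{f(E')})$, which meet each other only at terminals of children. By the preceding assertion, $B(E')$ contains only terminals which are adjacent to $E'$ in $\mathcal T(E)$.

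Since $\mathcal T(E)$ is a tree and a Jordan curve has no cut point, a Jordan curve in $B_E$ lies in a single $B(E')$. It is therefore the image under $g_i$ of a Jordan curve in $B_{f(E')}$. Repeating this, we either reach a dead block or find that the curve has diameter zero. Both are impossible.

\smallskip
Thus any two points of $B_E$ are joined in $B_E$ by a unique arc. Let $G_E$ be the union of the arcs joining the terminals of $E$. It is a finite tree. For live $E$, the union of the arcs from $t_{j-1}$ to $t_j$ inside the paths (\ref{eq:rec}) contains the arc from $a$ to $b$. Hence $f(G_E)\subset G$, where
$$G=\bigcup_EG_E.$$
The trees $G_E$ meet only in $T$, so $G$ is a graph. Dead blocks miss $X_1$, so $f(G\cap X_1)\subset G$.

It remains to approximate a curve $\gamma=\gamma_j$. On each component of the complement of $\gamma^{-1}(T)$, the curve stays in one set $Y_u$ with $u$ full. By uniform continuity, only finitely many of these intervals have their ends mapped to different points of $T$. There is at least one, since $\diam\gamma>6\eta$. On each of them $\gamma$ joins two terminals of a block $E$, and we replace it by the arc in $G_E$. Between two consecutive such intervals $\gamma$ visits only one point of $T$, and we replace it by that constant. No point is moved by more than $3\eta$.
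\end{proof}

\begin{thm}\label{thm:closing}
Let $X_0$ be a frame, and let $\Lambda\supset\Ch\sm\inte X_1$ be a nondegenerate locally connected continuum. Suppose that $f(\Lambda)\subset\Lambda$ and that $f$ is expanding on $\Lambda\cap X_0$. Let finitely many nonconstant closed curves in $\Lambda$ and $\eps>0$ be given. Then the $\eps$-neighborhood of $\Lambda$ contains a graph $G$ such that $f(G\cap X_4)\subset G$ and each given curve is $\eps$-close to a closed curve in $G$.
\end{thm}

\begin{proof}
Apply Proposition \ref{pro:arcs} with a much smaller $\eps$. Then $f$ is expanding on $K\cap X_3$, and the approximating curves are nonconstant. Apply Proposition \ref{pro:graph} with the frame $X_3$.
\end{proof}

\section{Puzzles}\label{sec:puzzle}

\begin{thm}\label{thm:puzzle}
A rational map $f$ of degree at least two has a generating puzzle if and only if it is shrinking.

Suppose $f$ is shrinking, and let $\eps>0$ and a finite set $A\subset J$ be given. Then the generating puzzle can be chosen so that
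\begin{enumerate}
\item the pieces of all depths are discs of diameter less than $\eps$,
\item $\bigcap_nf^{-n}(X)=J$,
\item its graph misses the forward orbits of the points of $A$ and of the critical points in $J$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose $f$ is shrinking, and take $X_0$ from Lemma \ref{lem:frame}. We may assume that $\eps$ is less than $r/2$, less than $\dist(X_4,\Ch\sm X_3)$, and less than the distance between any two critical values. We also take it so small that domains of diameter at most $\eps$, and their pullbacks of level one, are small enough to have fillings.

Add to $A$ the critical points in $J$. Let $A'$ consist of one point from the $\omega$-limit set of each point of $A$. A closed forward invariant set which misses $A'$ misses the whole forward orbit of $A$. Apply Proposition \ref{pro:wall} to $A'$ and $\eps/100$. The resulting continuum $\Lambda$ contains $\Ch\sm\inte X_1$. There is no critical point in $\Lambda\cap X_0$, so $f$ is expanding on this set by Lemma \ref{lem:frame}.

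Cover $X_4$ by finitely many balls $B(z_j,\eps/10)$ with $z_j\in X_4$. Approximate the circles $\partial B(z_j,\eps/5)$ by closed curves in $\Lambda$, and apply Theorem \ref{thm:closing}. We obtain a graph $G_0$ with $f(G_0\cap X_4)\subset G_0$, containing a closed curve $\eps/10$-close to each circle. We take $G_0$ so near $\Lambda$ that it misses $A'$ and that $f$ is expanding on $G_0\cap X_0$.

Let $U$ be a component of $\Ch\sm G_0$ whose closure meets $X_4$. It meets some $B(z_j,\eps/10)$. Since the $j$th curve winds once around this ball, $U\subset B(z_j,3\eps/10)$. Let $\mathcal P$ be the set of maximal elements among the fillings of these components. This is a finite family of disjoint discs of diameter less than $\eps$, and the union $G$ of their boundaries is a subgraph of $G_0$. The union $X$ of their closures satisfies
$$X_4\subset\inte X\subset X\subset X_3.$$
So $f^{-1}(X)\subset X_4\subset\inte X$. Thus $X$ is a frame, and (2) holds.

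We check the Markov property. Let $P=\hat U\in\mathcal P$, and let $P'$ be a component of $f^{-1}(P)$. Since $P$ contains at most one critical value, $P'$ is a disc, and $f:P'\to P$ is a power map in suitable coordinates. The set $P\sm U$ is compact. Hence $P'$ is exhausted by an increasing sequence of Jordan domains whose boundaries are mapped into $U$. These boundaries lie in $X_4$, so they miss $G_0$. Each of the Jordan domains therefore lies in the filling of a component of $\Ch\sm G_0$ which meets $X_4$. Consequently $P'$ lies in a member of $\mathcal P$.

Thus $\mathcal P$ is a puzzle. Every piece lies in a member of $\mathcal P$, and so contains at most one critical value. By induction all pieces are discs, which gives (1). Each member lies in a ball $B(z,r)$ with $z\in J$, so the puzzle is generating. The set $G\cap J$ is closed, forward invariant and disjoint from $A'$, which gives (3).

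Conversely, suppose $f$ has a generating puzzle, with graph $G$ and frame $X$. We first show that, for small $\eps_0>0$, a continuum $E$ which meets $J$ and satisfies $\diam f^n(E)\le\eps_0$ for all $n\ge0$ is a point. All images of $E$ lie in $X$. If none meets $G$, then $E$ lies in a piece of every depth, and so it is a point. If $f^n(x)\in G$ for some $x\in E$, the rest of the orbit of $x$ stays in $G$. Then (\ref{eq:shadow}) shows that $f^n(E)$ is a point, and so is $E$.

By compactness in the Hausdorff metric, for every $\delta>0$ there is $n(\delta)$ with the following property. A continuum $E$ meeting $J$, with $\diam f^j(E)\le\eps_0$ for $0\le j\le n(\delta)$, has diameter less than $\delta$. Choose $\delta'$ so that pullbacks of level one of continua of diameter less than $\delta'$ have diameter at most $\eps_0$. Choose $r$ so that pullbacks of closed balls of radius $r$, of levels at most $n(\delta')$, have diameter at most $\eps_0$.

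Consider such a ball centered in $J$. By induction, all its pullbacks have diameter at most $\eps_0$. Indeed, if this holds up to a level $n\ge n(\delta')$, then the pullbacks of level $n$ have diameter less than $\delta'$, so it holds at level $n+1$. Therefore, for every $\delta$, the pullbacks of level at least $n(\delta)$ have diameter less than $\delta$. So $f$ is shrinking.
\end{proof}

Take a puzzle from Theorem \ref{thm:puzzle}, with $A\ne\emptyset$. A {\em nest} is a sequence $P_0\supset P_1\supset\cdots$ in which $P_n$ is a piece of depth $n$. The nests form a totally disconnected compact space $\Sigma$, with the shift $\sigma((P_n)_n)=(f(P_{n+1}))_n$.

\begin{co}\label{co:code}
The formula $\{\Pi((P_n)_n)\}=\bigcap_n\overline{P_n}$ defines a continuous surjection $\Pi:\Sigma\to J$ with $\Pi\circ\sigma=f\circ\Pi$. Every point of $J$ whose orbit misses $G$ has exactly one preimage. This applies to all critical points in $J$. It also applies to almost every point for any ergodic invariant probability measure with support $J$, for instance the Brolin--Lyubich measure.
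\end{co}

\begin{proof}
The pieces of depth $n$ are open, disjoint and finite in number. Their closures cover $f^{-n}(X)$, and their diameters tend to zero. Together with (2) and (3) of Theorem \ref{thm:puzzle}, this gives all the assertions except the last. The set $G\cap J$ is forward invariant, so it has measure zero or one. It is a proper closed subset of the support, so its measure is zero.
\end{proof}

\section{Persistence}\label{sec:pers}

Here $f$ need not be shrinking. The argument is the usual one for hyperbolic sets (compare \cite{Re}), with an adjustment where orbits leave the frame.

\begin{thm}\label{thm:pers}
Let $\mathcal P$ be a puzzle for $f$, with graph $G$ and frame $X$. For every rational map $\tilde f$ of the same degree sufficiently near $f$, there is a homeomorphism $H$ of $\Ch$ such that $H(\mathcal P)$ is a puzzle for $\tilde f$ with frame $X$, and
$$\tilde f\circ H=H\circ f\quad\text{on }G\cap f^{-1}(X).$$
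The restriction $H|G$ depends holomorphically on $\tilde f$, and $H$ tends to the identity as $\tilde f\to f$.
\end{thm}

\begin{proof}
We may assume $\infty\notin G$. Put $X'=f^{-1}(X)$, and use the metric of Definition \ref{def:exp} for $G$. After adjusting $\theta$ and $r_0$, the branches $g_x$ continue to $\theta$-Lipschitz inverse branches $\tilde g_x$ of $\tilde f$, depending holomorphically on $\tilde f$.

Let $\chi$ be a smooth function, equal to one near $G\cap\partial X'$ and supported in a small neighborhood of this set. For $\tilde f$ near $f$, the map
$$\psi(x)=x+\chi(x)\bigl(\tilde g_x(f(x))-x\bigr)$$
is a diffeomorphism. It is the identity near $\partial X$, and $\tilde f\circ\psi=f$ near $G\cap\partial X'$.

Consider the continuous maps $h:G\to\mathbb C$ near the inclusion which equal $\psi$ on $G\sm\inte X'$. Replace $h(x)$ by $\tilde g_x(h(f(x)))$ for $x\in G\cap X'$. This does not change the values on $\partial X'$, and it defines a contraction. Its fixed point $h$ depends holomorphically on $\tilde f$, and is the inclusion for $\tilde f=f$. It satisfies $\tilde f\circ h=h\circ f$ on $G\cap X'$. Since $h$ is the identity near $\partial X$, we have $h=\psi$ on a fixed neighborhood of $G\sm\inte X'$ in $G$.

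Suppose $h(x)=h(y)$. As long as both orbits stay in $\inte X'$, the next points of the two orbits again have the same image under $h$, and so they are close. If both orbits stay forever, then $x=y$ by (\ref{eq:shadow}). Otherwise, at the first time one of them leaves, both points lie where $h=\psi$. Then they coincide, and again $x=y$ by (\ref{eq:shadow}).

Thus $h$ is a holomorphic motion of $G$ over a ball centered at $f$. By S\l odkowski's theorem \cite{Sl}, a holomorphic motion of a subset of $\Ch$ over a disc extends to a holomorphic motion of $\Ch$. Applying this on each complex line through $f$, we obtain quasiconformal extensions $H$. Their dilatation tends to one as $\tilde f\to f$, so they tend to the identity. The motion fixes $\partial X$, and hence $H(X)=X$.

By continuity, $X$ is a frame for $\tilde f$, and $\tilde f$ is expanding on $H(G)$. Let $x\in G$. If $x\in X'$, then $\tilde f(H(x))\in H(G)$. If $x\notin X'$, then $\tilde f(H(x))\notin X$. Indeed, near $G\cap\partial X'$ this point is $f(x)$, and elsewhere the assertion follows from continuity. Therefore each component of $\tilde f^{-1}(H(P))$, $P\in\mathcal P$, lies in $X\sm H(G)$, and so in a member of $H(\mathcal P)$.
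\end{proof}

\begin{co}
For $d\ge2$ and $\eps>0$, the rational maps of degree $d$ having a puzzle with all pieces of diameter less than $\eps$ form an open set. It contains every shrinking map of degree $d$, and in particular every topological Collet--Eckmann map.
\end{co}

\begin{proof}
Combine Theorems \ref{thm:puzzle} and \ref{thm:pers}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} D. V. Anosov, {\em Extension of zero-dimensional hyperbolic sets to locally maximal ones}, Sb. Math. {\bf 201} (2010).

\bibitem{As} M. Aspenberg, {\em The Collet--Eckmann condition for rational functions on the Riemann sphere}, Math. Z. {\bf 273} (2013).

\bibitem{BM} M. Bonk and D. Meyer, {\em Expanding Thurston maps}, Math. Surveys Monogr. 225, Amer. Math. Soc., 2017.

\bibitem{BH} B. Branner and J. H. Hubbard, {\em The iteration of cubic polynomials. Part II: patterns and parapatterns}, Acta Math. {\bf 169} (1992).

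\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, {\em Constructing subdivision rules from rational maps}, Conform. Geom. Dyn. {\bf 11} (2007), 128--136.

\bibitem{CGZ1} G. Cui, Y. Gao and J. Zeng, {\em Invariant graphs of rational maps}, arXiv:1907.02870.

\bibitem{CGZ2} G. Cui, Y. Gao and J. Zeng, {\em Invariant graphs in Julia sets and decompositions of rational maps}, arXiv:2408.12371.

\bibitem{DS} K. Drach and D. Schleicher, {\em Rigidity of Newton dynamics}, Adv. Math. {\bf 408} (2022).

\bibitem{FJ} F. T. Farrell and L. E. Jones, {\em Markov cell structures for expanding maps in dimension two}, Trans. Amer. Math. Soc. {\bf 255} (1979).

\bibitem{GHMZ} Y. Gao, P. Ha\"issinsky, D. Meyer and J. Zeng, {\em Invariant Jordan curves of Sierpi\'nski carpet rational maps}, arXiv:1511.02457.

\bibitem{Ha} M. Hata, {\em On the structure of self-similar sets}, Japan J. Appl. Math. {\bf 2} (1985).

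\bibitem{Hu} J. H. Hubbard, {\em Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in: Topological methods in modern mathematics, Publish or Perish, 1993.

\bibitem{Ka} A. Kameyama, {\em Coding and tiling of Julia sets for subhyperbolic rational maps}, arXiv:math/0306354.

\bibitem{Mi} J. Milnor, {\em Dynamics in one complex variable}, 3rd ed., Ann. of Math. Stud. 160, Princeton Univ. Press, 2006.

\bibitem{PR} F. Przytycki and J. Rivera-Letelier, {\em Statistical properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 40} (2007).

\bibitem{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, {\em Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. {\bf 151} (2003).

\bibitem{QWY} W. Qiu, X. Wang and Y. Yin, {\em Dynamics of McMullen maps}, Adv. Math. {\bf 229} (2012).

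\bibitem{Re} M. Rees, {\em Persistent Markov partitions for rational maps}, arXiv:1306.6166.

\bibitem{RL} J. Rivera-Letelier, {\em A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems {\bf 27} (2007).

\bibitem{Ro} P. Roesch, {\em On local connectivity for the Julia set of rational maps: Newton's famous example}, Ann. of Math. (2) {\bf 168} (2008).

\bibitem{Sh} M. Shishikura, {\em On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 20} (1987).

\bibitem{Sl} Z. S\l odkowski, {\em Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. {\bf 111} (1991).

\bibitem{Wh} G. T. Whyburn, {\em Analytic topology}, Amer. Math. Soc. Colloq. Publ. 28, 1942.

\end{thebibliography}

\end{document}
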